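\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}[subsection]
\newtheorem*{qn}{Question}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[subsection]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{The Action homomorphism, the Weil--Petersson form and fundamental groups of complete families of minimal models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
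\maketitle

\begin{abstract}
We show that a smooth polarized family of compact K\"ahler manifolds with nef canonical bundle over a simply connected compact K\"ahler base is a holomorphic fiber bundle. More generally, if a family over a compact K\"ahler base has $r$ effective parameters, then the fundamental group of the base carries a real cohomology class of degree two with non-zero $r$-th power. Hence complete families have large fundamental group, as predicted by the topological hyperbolicity conjecture of L\"u--Sun--Zuo. No Torelli theorem is assumed, nor is abundance. The proof computes in two ways the Action homomorphism that Shelukhin attached to the Donaldson--Fujiki moment map. On the zero set of the moment map it is a symplectic area, which is positive for a varying holomorphic family. On the other hand it vanishes, by an argument with quantum cohomology adapted from Schwarz and McDuff. As an application we show that a varying complete family of canonically polarized manifolds has infinite monodromy in the symplectic mapping class group.
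\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

In a holomorphic family of closed Riemann surfaces over a simply connected compact base all the fibers are isomorphic. Indeed the family defines a holomorphic map to Teichm\"uller space, which is a bounded domain. The theorem of the fixed part \cite{Griffiths} gives the same conclusion for polarized families whose members satisfy an infinitesimal Torelli theorem. However, the Torelli theorem fails already for some surfaces with ample canonical bundle, and no general analogue of the Bers embedding is known in higher dimensions.

The bases of families of manifolds with ample, or semi-ample, canonical bundle are nevertheless hyperbolic in many senses. Migliorini \cite{Migliorini} and Kov\'acs \cite{Kovacs} proved isotriviality over rational and elliptic curves. For canonically polarized fibers, Viehweg and Zuo \cite{VZ} proved Brody hyperbolicity and To and Yeung \cite{TY} proved Kobayashi hyperbolicity. Campana--P\u{a}un \cite{CP} and Popa--Schnell \cite{PS} showed that the base of a family of maximal variation is of log general type. None of these properties constrains the fundamental group, since there are simply connected projective manifolds with ample cotangent bundle (cf.\ \cite{BD}).

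L\"u, Sun and Zuo \cite{LSZ} proposed that these bases are also \emph{topologically} hyperbolic, a largeness condition on their fundamental groups. Their evidence consists of the families that satisfy an infinitesimal Torelli theorem, and of a weak form of the conjecture for certain elliptic surfaces. To our knowledge even the following first case has remained open.

\begin{qn}
Can a smooth polarized family of manifolds with ample, or semi-ample, canonical bundle over a simply connected projective manifold have two non-isomorphic fibers?
\end{qn}

We show that it cannot, and that it suffices for the fibers to be K\"ahler with nef canonical bundle. The main result, Theorem \ref{main}, says more: the Weil--Petersson class of a complete family comes from the cohomology of the fundamental group.

Our starting point is the work of Shelukhin \cite{Shelukhin}. By Donaldson \cite{Donaldson} and Fujiki \cite{Fujiki}, the Hamiltonian group of a closed symplectic manifold acts on the space $\J$ of compatible almost complex structures with the scalar curvature as a moment map. Extending a construction of Weinstein \cite{Weinstein}, Shelukhin assigned to a Hamiltonian loop the symplectic area of a disk in $\J$ spanning one of its orbits, minus the integral of the moment map along the orbit. He proved that this \emph{Action} is a characteristic number of the associated fibration over the sphere, and extended it to a quasimorphism. We use the identity
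\[\text{area}-\text{moment map}=\text{characteristic number}\]
to control the area. For a holomorphic family the area term is the $L^2$-energy of the variation of the complex structure, as in the work of Fujiki and Schumacher \cite{FS}. We remove the moment map term by choosing metrics of constant scalar curvature on the fibers. We then show that the characteristic number vanishes on every \emph{smooth} sphere in the base. This step is symplectic, since the family over such a sphere is a Hamiltonian fibration with no complex structure on its total space.

The closest earlier results on the vanishing are due to Schwarz \cite{Schwarz}, for symplectically aspherical fibers, and to McDuff \cite{McDuffMonodromy}. She treated several further classes of fibers by combining the Seidel representation \cite{Seidel,LMP,McDuffFibrations} with a relation of Lee and Pandharipande \cite{LP}. Our argument adapts her method, and we claim no novelty for the vanishing when the fiber is negatively monotone. The Seidel representation is also known to have algebro-geometric consequences for families over the projective line (cf.\ \cite{Pieloch}). Metrics of constant scalar curvature on a single minimal model were constructed by Jian--Shi--Song \cite{JSS}, Sj\"ostr\"om Dyrefelt \cite{SD} and Song \cite{Song}. We check that they can be chosen uniformly in a compact family.

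We do not prove the whole conjecture of \cite{LSZ}. We need complete subvarieties in the base, and our lower bound on the growth of the fundamental group is polynomial rather than exponential. These two points are taken up in Section \ref{discussion}.

\subsection{Families of minimal models}\label{families}

Manifolds are connected, fibers have real dimension $2n\geq 2$, and cohomology has real coefficients.

\begin{df}(Hamiltonian fibration)
A \emph{Hamiltonian fibration} is a smooth fiber bundle $f:X\to B$ with closed fiber $M$, together with a closed two-form $\tau$ on $X$ that is non-degenerate on the fibers. We denote by $V$ the vertical tangent bundle, and put $K=-c_1(V)\in H^2(X)$.
\end{df}

\begin{df}(Family of minimal models)
A \emph{family of minimal models} is a proper holomorphic submersion $f:X\to B$ of complex manifolds with connected fibers $X_b$, together with a closed real $(1,1)$-form $\eta$ on $X$, such that for all $b\in B$
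\begin{enumerate}
\item $\eta|_{X_b}$ is a K\"ahler form,
\item the canonical class of $X_b$ is nef, that is, it lies in the closure of the K\"ahler cone.
\end{enumerate}
Its \emph{variation} is the maximal rank of the Kodaira--Spencer maps $T_bB\to H^1(X_b,TX_b)$.
\end{df}

Such a family is a Hamiltonian fibration, and $K$ is its relative canonical class. The notion is preserved by holomorphic base change.

\begin{rmk}\label{polarized}
A line bundle on $X$ that is ample on the fibers has a Hermitian metric whose curvature is positive on the fibers, by a partition of unity on $B$. Hence the definition covers all smooth polarized families with nef canonical bundle, and in particular those with ample or semi-ample canonical bundle.
\end{rmk}

For a Hamiltonian fibration and a class $a\in H^2(X)$ with $\int_M a^n\neq0$, put
\begin{equation}\label{CM}
\lambda(a)=f_*(Ka^n)-\frac{n}{n+1}\,\frac{\int_M Ka^{n-1}}{\int_M a^n}\,f_*(a^{n+1})\in H^2(B),
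\end{equation}
where $f_*$ is integration over the fiber. For a polarized family this is a positive multiple of the first Chern class of the CM line bundle.

\subsection{The moment map and the Action form}

Let $(M,\om)$ be a closed symplectic manifold. A tangent vector to $\J$ at $J$ is a field $A$ of endomorphisms of $TM$ that anticommutes with $J$ and is symmetric for the metric $\om(\cdot,J\cdot)$. The K\"ahler form of $\J$ is
\[\Om_J(A,A')=\frac14\int_M\tr(JAA')\,\om^n.\]
We only need the moment map at integrable $J$. Let $\rho\in2\pi c_1(M)$ be the Ricci form, define $S(J)$ by $S(J)\om^n=n\rho\wedge\om^{n-1}$, and let $c$ be the mean of $S(J)$. For $H\in C^\infty(M,\R)$ put
\[\mu(H)(J)=\int_M(S(J)-c)H\,\om^n.\]

Now let $(f:X\to B,\tau)$ be a Hamiltonian fibration, and let $J$ be a complex structure on $V$ that makes each fiber a K\"ahler manifold with K\"ahler form $\om=\tau|_{X_b}$. A vector field $v$ on $B$ has a unique lift $v^h$ that is $\tau$-orthogonal to $V$. The flow of $v^h$ maps fibers to fibers symplectically, because $\tau$ is closed. Put
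\[A_v=L_{v^h}J,\qquad \kappa(v,w)=\tau(v^h,w^h).\]
On the fiber $X_b$ these depend only on the values of $v$ and $w$ at $b$. The first is a tangent vector to $\J$, and the second is a function.

\begin{df}(The Action form)
The \emph{Action form} is the two-form on $B$ given by
\[\fa(v,w)=\Om_J(A_v,A_w)-\mu(\kappa(v,w))(J).\]
\end{df}

\begin{prop}\label{action}
The form $\fa$ is closed and represents $2\pi\lambda([\tau])$.
\end{prop}

\begin{rmk}
For $B=S^2$, normalize $u=[\tau]$ by adding a class from the base so that $u^{n+1}=0$. Then $\int_{S^2}\lambda(u)=-\int_X c_1(V)u^n$. By \cite[Theorem 2]{Shelukhin}, this is, up to normalization, the Action homomorphism $\A_\mu$ evaluated on the clutching loop. Proposition \ref{action} is the version of that theorem for an arbitrary base. For fibers of constant scalar curvature it is the fiber integral formula of \cite{FS}. We include a short proof to fix the signs.
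\end{rmk}

\subsection{Vanishing of the Action on spheres}

The next theorem says that a fibration over the sphere whose fibers are minimal models has the intersection numbers of a product.

\begin{thm}\label{spheres}
Let $(\pi:P\to S^2,\tau)$ be a Hamiltonian fibration with fiber $M$. Assume that $V$ has a $\tau$-compatible complex structure for which $K$ is non-negative on every pseudoholomorphic sphere in every fiber. Then there is a class $s\in H_2(P;\Z)$ of degree one over $S^2$ such that $K(s)=0$ and
\begin{equation}\label{split}
\int_P D_0D_1\cdots D_n=\sum_{i=0}^n D_i(s)\int_M\prod_{j\neq i}D_j
\end{equation}
for all $D_0,\dots,D_n\in H^2(P)$. Consequently $\lambda(a)=0$ for all $a\in H^2(P)$ with $\int_Ma^n\neq0$.
\end{thm}

\begin{cor}\label{aspherical}
For a family of minimal models over any complex manifold $B$, every class $\lambda(a)$ vanishes on $\pi_2(B)$. Hence it is the pullback of a class in $H^2(\pi_1(B))$.
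\end{cor}

\subsection{Zeros of the moment map in a compact family}

In a family of minimal models the class
\[a_\eps=K+\eps[\eta],\qquad\eps>0,\]
restricts to a K\"ahler class on every fiber.

\begin{prop}\label{cscK}
Consider a family of minimal models over a compact base. For all small enough $\eps>0$ the class $a_\eps$ contains a closed real $(1,1)$-form $\tau$ whose restriction to every fiber is a K\"ahler form of constant scalar curvature.
\end{prop}

For this choice of $\tau$ only the area term of $\fa$ survives, and $\fa$ is a Weil--Petersson form in the sense of \cite{FS}.

\begin{prop}\label{positive}
For $\tau$ as in Proposition \ref{cscK}, the Action form is a semipositive $(1,1)$-form. Its kernel at each point lies in the kernel of the Kodaira--Spencer map. If $\fa$ vanishes identically, then the family is a holomorphic fiber bundle.
\end{prop}

\subsection{Fundamental groups of complete families}

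We can now state the main result. The base $B$ need not be compact.

\begin{thm}\label{main}
Let $X\to B$ be a family of minimal models, and let $g:Z\to B$ be a holomorphic map from a compact K\"ahler manifold. Let $r$ be the variation of the induced family over $Z$, and put $\Gamma=g_*\pi_1(Z)\subset\pi_1(B)$.
\begin{enumerate}
\item There is a class $\overline\lambda\in H^2(\Gamma)$ whose pullback to $Z$ is represented by a semipositive $(1,1)$-form, with kernel contained in that of the Kodaira--Spencer map.
\item The pullback of $\overline\lambda^{\,r}$ to $Z$ is non-zero. In particular $H^{2r}(\Gamma)\neq0$.
\item If $H^2(\Gamma)=0$, for example if $\Gamma$ is finite, then the family over $Z$ is a holomorphic fiber bundle.
\end{enumerate}
\end{thm}

The first corollary answers the Question.

\begin{cor}\label{isotrivial}
Let $X\to B$ be a family of minimal models with $\pi_1(B)$ finite. Assume that $B$ is compact K\"ahler, or that it is the complement of a closed subvariety of codimension at least two in a projective variety. Then $X\to B$ is a holomorphic fiber bundle.
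\end{cor}

Following Koll\'ar \cite{Kollar}, a projective manifold $B$ has \emph{large fundamental group} if for every irreducible subvariety of positive dimension, the fundamental group of its normalization has infinite image in $\pi_1(B)$.

\begin{cor}\label{large}
Let $X\to B$ be a family of minimal models of variation $r$ over a projective manifold of dimension $d$.
\begin{enumerate}
\item If the isomorphism type of the fiber is non-constant along every curve in $B$, then $B$ has large fundamental group.
\item If $r=d$, then the fundamental class of $B$ has non-zero image in $H_{2d}(\pi_1(B);\R)$.
\item If the Kodaira--Spencer map is everywhere injective, then $B$ has a K\"ahler form that vanishes on $\pi_2(B)$.
\item For a word metric on $\pi_1(B)$ there is $C>0$ such that the ball of radius $\ell$ has at least $C\ell^{2r}$ elements for all $\ell\geq1$.
\end{enumerate}
\end{cor}

\begin{rmk}\label{sharp}
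The hypotheses on the family are needed. The twistor family of a K3 surface varies over the projective line, and admits no form $\eta$. Blowing up the diagonal in $S\times S$, for a smooth quintic surface $S$, gives a varying family over the simply connected base $S$. Its fibers are of general type but not minimal. Finally, Lefschetz pencils show that singular fibers cannot be allowed.
\end{rmk}

\subsection{Application to symplectic mapping class groups}

If the fibers have ample canonical bundle, we can choose $\eta$ in the class $K$ by Remark \ref{polarized}. The fiber is then a symplectic manifold $(M,\om)$ with $[\om]=-c_1(M)$, and parallel transport defines the monodromy homomorphism from the fundamental group of the base to $\pi_0Symp(M,\om)$.

\begin{thm}\label{mcg}
Consider a family of canonically polarized manifolds of variation $r$ over a compact K\"ahler manifold, and let $\Gamma\subset\pi_0Symp(M,\om)$ be the image of its monodromy. There is a class in $H^2(\pi_0Symp(M,\om))$ whose $r$-th power is non-zero on $\Gamma$. In particular $\Gamma$ is infinite if $r>0$.
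\end{thm}

\section{Proofs}

\subsection{The Action form}

We prove Proposition \ref{action}.

\begin{proof}
Define a connection $\nabla^0$ on $V$ as follows. In the vertical directions it is the Levi-Civita connection of the fibers. In the horizontal directions it is determined by $\nabla^0_{v^h}\xi=[v^h,\xi]$ for vertical vector fields $\xi$. It preserves $\om$. Moreover $\nabla^0J$ vanishes in the vertical directions, and $\nabla^0_{v^h}J=A_v$.

The connection $\nabla=\nabla^0-\frac12J\,\nabla^0J$ preserves both $\om$ and $J$. Since $\nabla^0J$ anticommutes with $J$, the two curvatures are related by
\[R(y,y')=R^0(y,y')-\tfrac12J[R^0(y,y'),J]-\tfrac14[\nabla^0_yJ,\nabla^0_{y'}J].\]
Hence the closed two-form $\widetilde\rho=\frac12\tr(JR)$, which represents $2\pi c_1(V)=-2\pi K$, satisfies
\begin{equation}\label{rho}
\widetilde\rho(y,y')=\tfrac12\tr\big(JR^0(y,y')\big)-\tfrac14\tr\big(J\,\nabla^0_yJ\,\nabla^0_{y'}J\big).
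\end{equation}
On each fiber it is the Ricci form.

The field $Y=[v^h,w^h]-[v,w]^h$ is vertical, and
\[R^0(v^h,w^h)\xi=[Y,\xi]-\nabla^0_Y\xi=-\nabla^0_\xi Y.\]
Therefore $\tr(JR^0(v^h,w^h))=-\mathrm{div}(JY)$, which integrates to zero over each fiber. By Equation \ref{rho},
\[\int_{X_b}\widetilde\rho(v^h,w^h)\,\om^n=-\Om_J(A_v,A_w).\]
The form $\tau$ has no component with one vertical and one horizontal argument. Consequently
\begin{align*}
f_*(\widetilde\rho\wedge\tau^n)(v,w)&=-\Om_J(A_v,A_w)+\int_{X_b}S(J)\,\kappa(v,w)\,\om^n,\\
f_*(\tau^{n+1})(v,w)&=(n+1)\int_{X_b}\kappa(v,w)\,\om^n.
\end{align*}
Thus
\[\fa=-f_*(\widetilde\rho\wedge\tau^n)+\frac{c}{n+1}f_*(\tau^{n+1}).\]
The number $c=-2\pi n\int_MK[\tau]^{n-1}/\int_M[\tau]^n$ does not depend on the fiber. Hence $\fa$ is closed, and its class is $2\pi\lambda([\tau])$ by Equation \ref{CM}.
\end{proof}

\subsection{Quantum cohomology of a fibration over the sphere}

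In this section we prove Theorem \ref{spheres} and Corollary \ref{aspherical}. We first fix notation and state the facts that we use.

Add to $\tau$ a large multiple of the pullback of an area form on $S^2$. This gives a symplectic form on $P$, and \emph{area} refers to this form. Extend the given complex structure on $V$ by the horizontal lift of the complex structure of $S^2$. The result is a compatible almost complex structure on $P$ for which $\pi$ is holomorphic. Call a class $\beta\in H_2(P;\Z)$ \emph{effective} if it is represented by a stable holomorphic sphere, possibly constant. Non-zero effective classes have positive area, and there are finitely many of them below any given area.

Let $e\in H^2(P)$ be the class dual to a fiber, so that $e^2=0$ and $c_1(P)=2e-K$. For effective $\beta$ we have $e(\beta)\geq0$. If $e(\beta)=0$ then the sphere lies in a fiber. Hence by assumption
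\begin{equation}\label{nef}
\beta\text{ effective and }e(\beta)=0\quad\Longrightarrow\quad K(\beta)\geq0.
\end{equation}

By a \emph{series} we mean a formal sum $\sum_\beta x_\beta q^\beta$, with coefficients in $H^{\mathrm{even}}(P)$, that has finitely many terms below any given area. All the operations below are extended to series linearly in the variables $q^\beta$. The genus zero Gromov--Witten invariants of $P$ define the quantum product
\[x*y=\sum_\beta(x*y)_\beta\,q^\beta,\qquad\int_P(x*y)_\beta\,z=\langle x,y,z\rangle_\beta.\]
We use the following standard properties, which hold for every closed symplectic manifold \cite{FO,LT}.
\begin{enumerate}
\item[(Q1)] The invariants are symmetric, and vanish unless $\beta$ is effective. The coefficient $(x*y)_0$ is the cup product $xy$.
\item[(Q2)] The class $(x*y)_\beta$ has degree $\deg x+\deg y-2c_1(P)(\beta)$.
\item[(Q3)] For $D\in H^2(P)$ and $\beta\neq0$ we have $\langle D,x,y\rangle_\beta=D(\beta)\langle x,y\rangle_\beta$.
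\item[(Q4)] The product $*$ is commutative and associative, with unit $1$.
\end{enumerate}

For classes $x$ and $y$, let $x\bullet y$ be the part of $x*y$ with $e(\beta)=0$, and let $T(x)$ be the part of $e*x$ with $e(\beta)=1$. The product $\bullet$ is commutative and associative, because $e\geq0$ on effective classes. By (Q3) we have $e\bullet x=ex$, and the part of $D*x$ with $e(\beta)=1$ is
\[T_D(x)=\sum_{e(\beta)=1}D(\beta)\,(e*x)_\beta\,q^\beta.\]
Put $Q=T(e)=\sum_sQ_sq^s$. By (Q2), the class $Q_s$ has degree $2K(s)$. Thus $Q_s=0$ for $K(s)<0$, and $Q_s=n_s\cdot1$ with $n_s\in\R$ for $K(s)=0$. Write
\[N=\sum_{K(s)=0}n_sq^s,\qquad N_D=\sum_{K(s)=0}D(s)\,n_sq^s.\]

By (Q3), the restriction of $Q_s$ to $M$ pairs with a cycle in $M$ to give the one-point invariant of that cycle in the class $s$. So $Q|_M$ is the Seidel element of $P$, up to a monomial factor. The last fact that we need is due to Seidel \cite{Seidel} and Lalonde--McDuff--Polterovich \cite{LMP}, and in full generality to McDuff \cite{McDuffFibrations}.
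\begin{enumerate}
\item[(Q5)] The Seidel element is invertible in the quantum cohomology ring of $M$.
\end{enumerate}

\begin{lma}\label{nonzero}
The series $N$ is non-zero.
\end{lma}

\begin{proof}
Every holomorphic sphere in $M$ has $c_1\leq0$. By (Q1) and (Q2) for $M$, each coefficient of the quantum product of two classes of $M$ has degree at least the sum of their degrees. Hence the series whose coefficients have positive degree form a proper ideal in the quantum cohomology of $M$. If $N=0$ then $Q|_M$ lies in this ideal, contrary to (Q5).
\end{proof}

Call a series \emph{non-negative} if all its terms have $K(\beta)\geq0$. Write $x\equiv y$ if all the terms of $x-y$ have $K(\beta)>0$. By (\ref{nef}), the product $\bullet$ of non-negative series is non-negative, and multiplication by a non-negative series respects $\equiv$. Put
\[\Psi(x)=e\,T(x).\]
The next lemma is the form in which we use the relation of \cite{LP}.

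\begin{lma}\label{relation}
For $D\in H^2(P)$ and a non-negative series $x$,
\[\Psi(D\bullet x)\equiv D\bullet\Psi(x)+N_D\,ex.\]
\end{lma}

\begin{proof}
By linearity we may assume that $x$ is a cohomology class. The part of the identity $D*(e*x)=e*(D*x)$ with $e(\beta)=1$ reads
\[D\bullet T(x)+T_D(ex)=e\,T_D(x)+T(D\bullet x).\]
Multiply it by $e$. Since $e^2=0$ and $e(D\bullet y)=D\bullet(ey)$, we obtain
\begin{equation}\label{first}
\Psi(D\bullet x)=D\bullet\Psi(x)+e\,T_D(ex).
\end{equation}
Similarly, the part of $(e*e)*x=e*(e*x)$ with $e(\beta)=1$ reads $Q\bullet x=e\,T(x)+T(ex)$. Hence $e\,T(ex)=e(Q\bullet x)$, that is,
\[e\,(e*ex)_\beta=\sum_{\substack{s+\beta'=\beta\\ e(\beta')=0}}e\,(Q_s*x)_{\beta'}\qquad\text{for }e(\beta)=1.\]
Every non-zero term on the right has $K(s)\geq0$ and $K(\beta')\geq0$. So the sum vanishes if $K(\beta)<0$. If $K(\beta)=0$, then only terms with $K(s)=0$ occur. In these terms $Q_s$ is a multiple of the unit, which forces $\beta'=0$, and the sum equals $n_\beta\,ex$. Multiplying by $D(\beta)q^\beta$ and summing over $\beta$ gives $e\,T_D(ex)\equiv N_D\,ex$. The lemma now follows from Equation \ref{first}.
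\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
Put $x=D_0\bullet\cdots\bullet D_n$, and let $x^{(i)}$ be the same product with the factor $D_i$ omitted. We have $\Psi(1)=0$, since $e*1=e$. Applying Lemma \ref{relation} once for each factor, we obtain
\begin{equation}\label{iterated}
\Psi(x)\equiv\sum_{i=0}^nN_{D_i}\,e\,x^{(i)}.
\end{equation}
We integrate both sides over $P$. By the symmetry of the invariants, $\int_P\Psi(x)=\int_PQx$. The coefficient $x_\beta$ has degree $2n+2+2K(\beta)$ with $K(\beta)\geq0$. So it vanishes unless it has top degree, and only the degree zero part of $Q$ contributes to the integral. Therefore
\begin{equation}\label{integrated}
N\int_Px\equiv\sum_{i=0}^nN_{D_i}\int_Mx^{(i)}.
\end{equation}

By Lemma \ref{nonzero} there is a class $s$ of least area among those with $K(s)=0$ and $n_s\neq0$. It does not depend on the classes $D_i$. We compare the coefficients of $q^s$ in Equation \ref{integrated}. The series $x$ and $x^{(i)}$ consist of the corresponding cup products together with terms of positive area. By the minimality of $s$ the latter terms do not contribute. Hence
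\[n_s\int_PD_0\cdots D_n=n_s\sum_{i=0}^nD_i(s)\int_M\prod_{j\neq i}D_j,\]
which gives Equation \ref{split}.

Finally, since $K(s)=0$, Equation \ref{split} yields
\[\int_PKa^n=n\,a(s)\int_MKa^{n-1},\qquad\int_Pa^{n+1}=(n+1)\,a(s)\int_Ma^n.\]
Substituting into Equation \ref{CM} we find $\lambda(a)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{aspherical}]
Pull the family and the form $\eta$ back by a smooth map $S^2\to B$. We obtain a Hamiltonian fibration whose fibers are among the complex manifolds $X_b$. A nef class is non-negative on every curve, so Theorem \ref{spheres} applies. Since $\lambda(a)$ is natural under pullback, it vanishes on $\pi_2(B)$. The last statement follows from the Hopf exact sequence
\begin{equation}\label{Hopf}
0\to H^2(\pi_1(B))\to H^2(B)\to\mathrm{Hom}(\pi_2(B),\R).\qedhere
\end{equation}
\end{proof}

\subsection{Constant scalar curvature in a compact family}

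We prove Proposition \ref{cscK}. The existence argument on each fiber follows the strategy of \cite{JSS,SD,Song}. Our task is to show that $\eps$ can be chosen independently of the fiber.

Let $(M,\om)$ be a compact K\"ahler manifold, with $\mathrm{Vol}=\int_M\om^n$, and write $\om_\varphi=\om+\ddb\varphi$ for a K\"ahler potential $\varphi$. For a closed real $(1,1)$-form $\chi$ put $c_\chi=n[\chi][\om]^{n-1}/\mathrm{Vol}$. Define the functional $\E_\chi$ on potentials by $\E_\chi(0)=0$ and
\[\frac{d}{dt}\E_\chi(\varphi_t)=\frac1{\mathrm{Vol}}\int_M\dot\varphi_t\,\big(n\chi\wedge\om_{\varphi_t}^{n-1}-c_\chi\om_{\varphi_t}^n\big).\]
It is linear in $\chi$, and it changes by a bounded amount when $\chi$ varies in its class. The functional $\E_\om$ is the difference of the two Aubin functionals, so that
\[0\leq\E_\om(\varphi)\leq\frac1{\mathrm{Vol}}\int_M\varphi\,(\om^n-\om_\varphi^n).\]
By \cite{XChen}, the K-energy is
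\[\mathcal{M}(\varphi)=\frac1{\mathrm{Vol}}\int_M\log\frac{\om_\varphi^n}{\om^n}\;\om_\varphi^n+\E_{-\mathrm{Ric}(\om)}(\varphi).\]
We use the following results.
\begin{enumerate}
\item[(K1)] (Chen--Cheng \cite{CC}.) If $\mathcal{M}\geq C_1\E_\om-C_2$ with $C_1>0$, then $[\om]$ contains a metric of constant scalar curvature.
\item[(K2)] (G.~Chen \cite[Theorem 1.1]{GChen}.) Let $\chi$ be a K\"ahler form. Suppose that for some $\delta'>0$ we have
\[\big(c_\chi-(n-p)\delta'\big)\,[\om]^p\cdot Y\geq p\,[\chi][\om]^{p-1}\cdot Y\]
for all subvarieties $Y$ of dimension $p$, where $1\leq p\leq n$. Then $\E_\chi$ is bounded below.
\item[(K3)] (Lichnerowicz--Matsushima, cf.\ \cite{LS}; Berman--Berndtsson \cite{BB}.) For a metric of constant scalar curvature, the holomorphic vector fields are spanned over $\mathbb{C}$ by the parallel fields and the Hamiltonian Killing fields. Any two such metrics in one K\"ahler class are related by an element of the identity component of the automorphism group.
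\end{enumerate}

\begin{proof}[Proof of Proposition \ref{cscK}]
\emph{Step 1: a uniform bound on the entropy.} Let $\theta$ be a closed real $(1,1)$-form on $X$ in the class $K$. Since the base is compact, there is $C_0>0$ such that $\theta+\eps\eta\leq C_0\eta$ on all the fibers, for $0<\eps\leq1$. By \cite[Proposition 2.1]{Tian} there is $\alpha>0$ such that the integrals
\[\int_{X_b}e^{-\alpha(\varphi-\sup\varphi)}\,\eta^n\]
are bounded as $\varphi$ ranges over the smooth functions on $X_b$ with $C_0\eta+\ddb\varphi\geq0$. The exponent $\alpha$ given by that proof depends only on a lower bound for the Green function and on a finite system of holomorphic charts with bounded local potentials. These data can be chosen locally uniformly in $b$. So we may take the same $\alpha$ for all $b$.

Fix $b$ and $\eps\leq1$, and let $\om$ be a K\"ahler form on $X_b$ in the class $a_\eps$. In Steps 1--3, constants denoted by $C$ may depend on these choices. The form $\om$ differs from $\theta+\eps\eta$ by $\ddb$ of a smooth function. Hence $\int e^{-\alpha(\varphi-\sup\varphi)}\om^n\leq C$ for all potentials $\varphi$ of $\om$. Jensen's inequality gives
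\begin{equation}\label{entropy}
\frac1{\mathrm{Vol}}\int\log\frac{\om_\varphi^n}{\om^n}\;\om_\varphi^n\geq\frac{\alpha}{\mathrm{Vol}}\int(\sup\varphi-\varphi)\,\om_\varphi^n-C\geq\alpha\,\E_\om(\varphi)-C.
\end{equation}
Put $\delta=\alpha/4\pi$.

\emph{Step 2: the choice of $\eps$.} Let $\nu$ be the largest integer $j\geq0$ for which $K^j$ is non-zero in $H^{2j}(X_b)$. It does not depend on $b$. Since $K$ is nef on $X_b$, the class $K^\nu$ contains a closed positive current. This current is non-zero, so $\int_{X_b}K^\nu\eta^{n-\nu}>0$. For a subvariety $Y\subset X_b$ of dimension $p$ put
\[t_j=\binom pj\eps^{p-j}\,K^j[\eta]^{p-j}\cdot Y.\]
These numbers are non-negative, and they vanish for $j>\nu$. Therefore
\begin{equation}\label{slope}
p\,Ka_\eps^{p-1}\cdot Y=\sum_jj\,t_j\leq\nu\sum_jt_j=\nu\,a_\eps^p\cdot Y.
\end{equation}
For $Y=X_b$ the term $t_\nu$ dominates as $\eps\to0$. Hence the numbers
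\[\nu_\eps=n\int_{X_b}Ka_\eps^{n-1}\Big/\int_{X_b}a_\eps^n,\]
which do not depend on $b$, tend to $\nu$. We assume from now on that $\eps\leq1$ is so small that $\nu-\nu_\eps\leq\delta/2$.

\emph{Step 3: existence on every fiber.} Let $\chi$ be a K\"ahler form on $X_b$ in the class $K+\delta a_\eps$. Then $c_\chi=\nu_\eps+n\delta$. For $p\leq n-1$ we have
\[c_\chi-(n-p)\frac\delta2=\nu_\eps+p\delta+(n-p)\frac\delta2\geq\nu+p\delta.\]
By (\ref{slope}) the inequality in (K2) holds for these $p$, with $\delta'=\delta/2$. For $p=n$ it is an equality. Thus $\E_\chi$ is bounded below. The forms $-\mathrm{Ric}(\om)$ and $2\pi(\chi-\delta\om)$ are cohomologous, so
\[\E_{-\mathrm{Ric}(\om)}\geq-2\pi\delta\,\E_\om-C=-\frac\alpha2\,\E_\om-C.\]
Together with (\ref{entropy}) this gives $\mathcal{M}\geq\frac\alpha2\E_\om-C$. By (K1), the class $a_\eps$ on $X_b$ contains a metric $\om_b$ of constant scalar curvature.

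\emph{Step 4: uniqueness and smooth dependence.} The metric $\om_b$ has no non-zero Hamiltonian Killing field. Otherwise $X_b$ would carry a non-trivial holomorphic Hamiltonian circle action. The closure of a generic orbit of its complexification is a rational curve joining the minimum of the Hamiltonian to its maximum. The weights of the action are non-negative at one end and non-positive at the other, and they are not all zero. So $c_1(X_b)$ is positive on this curve, which is impossible since $K$ is nef.

By (K3), the identity component of the automorphism group of $X_b$ therefore acts by isometries, and $\om_b$ is unique. Write
\[\om_b=(\theta+\eps\eta)|_{X_b}+\ddb\varphi_b,\qquad\int_{X_b}\varphi_b\,\eta^n=0.\]
The linearization of the scalar curvature with respect to the potential at $\om_b$ is a non-zero multiple of the Lichnerowicz operator. This operator is self-adjoint and elliptic, and its kernel consists of the potentials of Hamiltonian Killing fields \cite{LS}, hence of the constants. By the implicit function theorem and elliptic regularity, $\varphi_b$ extends to a smooth family of normalized solutions on the nearby fibers. By uniqueness these are the functions $\varphi_{b'}$. Thus the $\varphi_b$ define a smooth function $\varphi$ on $X$, and $\tau=\theta+\eps\eta+\ddb\varphi$ is the required form.
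\end{proof}

\subsection{Positivity of the area term}

We prove Proposition \ref{positive}.

\begin{proof}
The scalar curvature of each fiber is constant, so the moment map term vanishes and $\fa(v,w)=\Om_J(A_v,A_w)$. Denote by $I$ the complex structure of $X$, so that $J=I|_V$, and by $i$ that of $B$. Since $\tau$ has type $(1,1)$, the horizontal distribution is $I$-invariant, and hence $(iv)^h=Iv^h$. The integrability of $I$ means that $L_{Iy}I=I\circ L_yI$ for every vector field $y$ on $X$. Restricting to $V$ we get
\[A_{iv}=JA_v.\]
As $A_v$ and $A_w$ anticommute with $J$, it follows that $\fa(iv,iw)=\fa(v,w)$ and
\[\fa(v,iv)=\frac14\int_{X_b}\tr(A_v^2)\,\om^n.\]
The endomorphism $A_v$ is symmetric. So this number is non-negative, and it vanishes only if $A_v=0$.

The Kodaira--Spencer class of $v$ is represented by $\overline\partial$ of the $(1,0)$-part of $v^h$, restricted to the fiber. This form vanishes when $A_v$ does, which proves the statement about the kernels. If $\fa=0$, then $A_v=0$ for all $v$, and parallel transport along any path in $B$ is a biholomorphism between fibers. All the fibers are then isomorphic, and the family is a holomorphic fiber bundle by the theorem of Fischer and Grauert \cite{FG}.
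\end{proof}

\subsection{Fundamental groups of complete families}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eps$ and $\tau$ as in Proposition \ref{cscK} for the induced family over $Z$, and let $\fa$ be the Action form on $Z$. By Proposition \ref{action} and naturality,
\[[\fa]=2\pi\,g^*\lambda(a_\eps).\]
By Corollary \ref{aspherical}, the class $2\pi\lambda(a_\eps)$ comes from $H^2(\pi_1(B))$. Let $\overline\lambda$ be the restriction of this group cohomology class to $\Gamma$. Its pullback to $Z$ is $[\fa]$, and the first statement follows from Proposition \ref{positive}.

Let $\om_Z$ be a K\"ahler form on $Z$, and put $d=\dim_{\mathbb{C}}Z$. The form $\fa$ is semipositive, and it has rank at least $r$ on a non-empty open set. Hence
\[\int_Z\fa^r\wedge\om_Z^{d-r}>0,\]
which proves the second statement.

If $H^2(\Gamma)=0$ and $d\geq1$, then $\int_Z\fa\wedge\om_Z^{d-1}=0$. By semipositivity $\fa=0$, and Proposition \ref{positive} gives the third statement.
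\end{proof}

\begin{proof}[Proof of Corollary \ref{isotrivial}]
If $B$ is compact K\"ahler, take $Z=B$. In the other case any two points of $B$ lie on an irreducible complete curve in $B$. Indeed a general complete intersection curve of high degree through the two points is irreducible and avoids a given subvariety of codimension at least two. Applying Theorem \ref{main} to the normalization of this curve, we see that the two fibers are isomorphic. We conclude by \cite{FG}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{large}]
For the first statement, choose an irreducible curve in the normalization of the given subvariety, and let $Z$ be the normalization of this curve. The family over $Z$ is not a fiber bundle, so $\pi_1(Z)$ has infinite image in $\pi_1(B)$.

The other statements use Theorem \ref{main} with $Z=B$. If $r=d$, then $\overline\lambda^{\,d}$ is non-zero on the image of the fundamental class. If the Kodaira--Spencer map is everywhere injective, then $\fa$ is a K\"ahler form, and its class comes from $\pi_1(B)$.

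Suppose finally that the growth estimate fails. By Gromov's theorem, in the form given by van den Dries and Wilkie \cite{DW}, the group $\pi_1(B)$ is then virtually nilpotent, with growth of degree less than $2r$. Its Hirsch length is at most the degree of growth, and its real cohomology vanishes above the Hirsch length. This contradicts $H^{2r}(\pi_1(B))\neq0$.
\end{proof}

\subsection{The symplectic monodromy}

We prove Theorem \ref{mcg}.

\begin{proof}
Put $\mathcal{H}=Symp(M,\om)$. The class
\[\lambda(K)=\frac1{n+1}f_*(K^{n+1})\]
is defined for every bundle with fiber $M$ and structure group $\mathcal{H}$, and so it defines an element of $H^2(B\mathcal{H})$.

A map $S^2\to B\mathcal{H}$ classifies a smooth bundle $P\to S^2$ with symplectic fibers. The class $K$ restricts to $[\om]$ on each fiber. By Thurston's construction \cite[Chapter 6]{MS}, it contains a closed form that restricts to the symplectic forms of the fibers. Thus $P$ is a Hamiltonian fibration. For any compatible complex structure on $V$, the value of $K$ on a holomorphic sphere in a fiber is its symplectic area, which is non-negative. Hence $\lambda(K)$ vanishes on $P$ by Theorem \ref{spheres}. By the sequence (\ref{Hopf}) for $B\mathcal{H}$, it comes from a class $\overline\lambda$ in the cohomology of $\pi_1(B\mathcal{H})=\pi_0\mathcal{H}$.

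For the given family we have $a_\eps=(1+\eps)K$, so $\lambda(a_\eps)=(1+\eps)^n\lambda(K)$. As in the proof of Theorem \ref{main}, the $r$-th power of this class is non-zero on the base. It is a multiple of the pullback of $\overline\lambda^{\,r}$ by the monodromy, which factors through $\Gamma$. Therefore $\overline\lambda^{\,r}$ is non-zero on $\Gamma$.
\end{proof}

\section{Discussion}\label{discussion}

\begin{enumerate}

\item Corollary \ref{aspherical} holds over any base, but we use positivity only on complete subvarieties. Over a punctured curve the integral of the Action form has boundary terms at the punctures. To treat all quasi-projective bases it would suffice to control these terms when the local monodromy is trivial. It would be interesting to know whether a degeneration of canonically polarized manifolds whose stable limit is singular always has symplectic monodromy of infinite order.

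\item For families of curves, McMullen \cite{McMullen} showed that the pullback of the Weil--Petersson class to Teichm\"uller space is represented by the differential of a bounded one-form. A similar bound on the universal cover of our base would make the fundamental group non-amenable, and hence of exponential growth. The quasimorphism of \cite{Shelukhin} extends the Action from loops to paths, and it is the natural tool for comparing the Weil--Petersson area of a disk with the holonomy around its boundary. Does this quasimorphism grow at most linearly with the length of the boundary? We do not know.

\item The blow-up example in Remark \ref{sharp} is birationally isotrivial. It is natural to ask whether every smooth family of varieties of general type over a simply connected projective manifold has this property. Our method would require a version of Theorem \ref{spheres} for singular minimal models.

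\item The proof of Proposition \ref{positive} uses only that the fibers have constant scalar curvature. Thus any varying holomorphic family over a simply connected compact K\"ahler base, with a closed $(1,1)$-form that induces such metrics on the fibers, has a sphere of non-zero Action. It therefore yields a Hamiltonian loop of infinite order. It would be interesting to study the loops that arise in this way from complete families of smooth K\"ahler--Einstein Fano manifolds.

\end{enumerate}

\end{document}
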